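\documentclass[a4paper]{article}
\usepackage[margin=.8in]{geometry}
\usepackage{indentfirst}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\sxc}{sxc}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\inter}{int}

\title{Linear Lower Bounds on the Semidefinite Programming Complexity of Non-Euclidean Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for each $p\neq2$, the $\ell_p$ ball in $\R^n$ has semidefinite extension complexity $\Omega(n)$. This improves the bound $2\sqrt{n-1}$ of Li and Shu, and has the optimal order for every rational $p$. For such $p$ we also find the complexity of approximating the ball within any given factor, up to constants depending on $p$. The linear bound extends to every rearrangement invariant norm other than the Euclidean one. These results come from an inequality valid for all convex bodies: if a body has a small semidefinite lift, then the expected maximum of a random linear function on it depends little on the law of the coefficients. We also show that the optimal self-concordant barrier parameter of the $\ell_p$ ball is $\Theta(1+|\frac12-\frac1p|^3n)$, uniformly in $p$ and $n$. This proves a conjecture of Bubeck, Cohen, Lee and Li in a sharp form.
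\end{abstract}

\section{Introduction}
The size of the smallest semidefinite program describing a convex body is known, even up to a constant factor, for few bodies with smooth boundary. Li and Shu \cite{LS} recently proved that a body whose extreme points form a semialgebraic set of dimension $d$ needs matrices of size at least $2\sqrt d$. For the Euclidean ball in $\R^n$ this gives the exact answer $\lceil2\sqrt{n-1}\rceil$. They point out that the same lower bound applies to the $\ell_p$ balls $B_p^n$, but that it is unlikely to be tight there, since it is within a constant factor of a dimension count. The standard descriptions of $B_p^n$, for fixed rational $p$, have size linear in $n$ \cite{BTN}.

The other known techniques do not close this gap. A linear lower bound holds for the polytopes $B_1^n$ and $B_\infty^n$ \cite{GRT}, but it uses chains of faces, which the other $\ell_p$ balls lack. The algebraic degree bound of Fawzi and Safey El Din \cite{FS} gives at most order $\sqrt n$ for fixed $p$. One can also use the fact that a semidefinite lift of size $r$ yields a self-concordant barrier with parameter $r$. Bubeck, Cohen, Lee and Li \cite{BCLL} showed that barriers on $B_p^n$ have parameter $\Omega(n^{|1-2/p|})$, which beats $\sqrt n$ when $p>4$ or $p<4/3$. For barriers invariant under sign changes and $p>2$, they obtained $n/(O(p)\log n)^{p/(p-2)}$, and they conjectured that the invariance is unnecessary. In the recent comparison of known bounds by Pirau and Hildebrand \cite[Section 4.3]{PH}, every bound for unrestricted barriers and $1<p<\infty$ is still polynomially smaller than $n$.

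We prove a linear lower bound for all $p\ne2$. The idea is to maximize a linear function with independent random coefficients. Over $B_p^n$, the maximum is governed by the $q$th absolute moment of the coefficients, where $1/p+1/q=1$. Over a body with a small lift, we show that essentially only their mean and variance matter. These two statements are compatible only if $q=2$.

The second statement is proved by Lindeberg's replacement method, after smoothing with a barrier. Koehler and Sohn \cite{KS} have combined these two tools to prove universality for random least squares problems. Here we use them to obtain a dimension-free inequality for support functions, and read it as a lower bound on the barrier parameter.

\subsection{Preliminaries and Statement of Main Results}
A \emph{convex body} $C\subseteq\R^n$ is a compact convex set with nonempty interior. Its \emph{semidefinite extension complexity} $\sxc(C)$ is the least $r$ for which $C=\pi(\{z\in\R^m:A(z)\succeq0\})$, with $\pi$ linear and $A:\R^m\to\Sym^r$ an affine map into the symmetric $r\times r$ matrices. It is infinite if there is no such description. The \emph{barrier parameter} $\nu(C)$ is the infimum of the parameters of self-concordant barriers on $C$. In Section \ref{sec:prelim} we recall this notion and the inequality $\sxc(C)\ge\nu(C)$.

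Let $h_C(y)=\max_{x\in C}\langle x,y\rangle$. For a compactly supported probability measure $\mu$ on $\R$, put
\[
 w_\mu(C)=\E\,h_C(X),\qquad X_1,\dots,X_n\text{ independent with law }\mu .
\]
For $p\in[1,\infty]$ we write $q$ for the conjugate exponent and $\gamma=|\frac12-\frac1p|=|\frac12-\frac1q|$. The letters $c$ and $K$ denote positive absolute constants that may change from line to line. Constants in $O$, $\Omega$ and $\Theta$ are absolute from here on, unless a subscript indicates otherwise.

\begin{theorem}\label{thm:main}
Let $C\subseteq RB_2^n$ be a convex body. Let $\mu,\mu'$ be probability measures on $[-L,L]$ with mean $0$ and variance $1$, and let $w=\max\{w_\mu(C),w_{\mu'}(C)\}$. Then
\[
 \sxc(C)\ \ge\ \nu(C)\ \ge\ \frac{|w_\mu(C)-w_{\mu'}(C)|^3}{2\cdot10^4\,L^2R^2\,w}.
\]
\end{theorem}

For $B_p^n$ this gives the lower bound $c\gamma^3n$. Semidefinite lifts have more regularity than general barriers, and we use it to improve the dependence on $p$.

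\begin{theorem}\label{thm:near}
For all $n\ge1$ and all $p\in[1,\infty]\setminus\{2\}$,
\[
 \sxc(B_p^n)\ \ge\ \frac{c\,\gamma}{\log^2(1/\gamma)}\;n .
\]
\end{theorem}

\subsection{Semidefinite Programming Descriptions of Non-Euclidean Balls}
We now draw consequences from Theorem \ref{thm:main}, using the standard facts collected in Section \ref{sec:prelim}. For $D\ge1$, let $\sxc_D(B_p^n)$ be the least value of $\sxc(C)$ over convex bodies with $B_p^n\subseteq C\subseteq DB_p^n$.

\begin{theorem}\label{thm:approx}
Let $p\in[1,\infty]\setminus\{2\}$ be rational or infinite. For all $n\ge1$ and $D\ge1$,
\[
 \sxc_D(B_p^n)=\Theta_p\big(\sqrt n+nD^{-1/\gamma}\big).
\]
In particular, $\sxc(B_p^n)=\Theta_p(n)$. The lower bound also holds for irrational $p$.
\end{theorem}
\begin{proof}
Polarity changes $\sxc$ by at most one (Lemma \ref{lem:lift}), so we may assume $p>2$. Then $1/q=1/2+\gamma$.

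Suppose $B_p^n\subseteq C\subseteq DB_p^n$. Lemma \ref{lem:lift} gives $\sxc(C)\ge\sqrt n$. The body $C'=C\cap n^\gamma B_2^n$ still contains $B_p^n$, and $\nu(C')\le\nu(C)+1\le2\nu(C)$. Let $\mu$ be uniform on $\{\pm1\}$. The support functions of $B_p^n$ and $n^\gamma B_2^n$ both equal $n^{1/q}$ at sign vectors, so $w_\mu(C')=n^{1/q}$. Let $L^2=2D^{1/\gamma}$, and let $\mu'$ give mass $1/(2L^2)$ to each of $\pm L$ and the remaining mass to $0$. Since $h_{C'}\le D\|\cdot\|_q$, Jensen's inequality gives
\[
 w_{\mu'}(C')\le D(nL^{q-2})^{1/q}=2^{-\gamma}n^{1/q}\le(1-\gamma/2)\,n^{1/q}.
\]
Theorem \ref{thm:main}, applied to $C'$ with $R=n^\gamma$, now yields
\begin{equation}\label{eq:cubic}
 \sxc(C)\ge\nu(C)\ge10^{-6}\,\gamma^3\,nD^{-1/\gamma}.
\end{equation}

For the upper bound we adapt the lift of the Euclidean ball in \cite{LS} and \cite[Example 1.5]{Thomas}. Let $m=\lfloor D^{1/\gamma}\rfloor$, and split $x\in\R^n$ into $k=\lceil n/m\rceil$ blocks $x^{(1)},\dots,x^{(k)}$ of length at most $m$. Let $C_0$ be the set of $x$ with $(\|x^{(j)}\|_2)_{j\le k}\in B_p^k$. Since $\|v\|_p\le\|v\|_2\le D\|v\|_p$ on $\R^m$, we have $B_p^n\subseteq DC_0\subseteq DB_p^n$.

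Put $a=\lceil\sqrt n\rceil$. Write the entries of $x$ into an $a\times b$ matrix $M(x)$, padded with zeros, so that different blocks use disjoint sets of columns $J_1,\dots,J_k$. This is possible with $b\le\sqrt n+k$. By the Schur complement, $x\in C_0$ if and only if there are $Y\in\Sym^b$ and $t\in\R^k$ with
\[
 \begin{pmatrix}I_a&M(x)\\M(x)^\intercal&Y\end{pmatrix}\succeq0,\qquad
 \Big(\sum_{l\in J_j}Y_{ll}\Big)^{p/2}\le t_j\quad(j\le k),\qquad\sum_jt_j\le1 .
\]
For rational $p$, the set $\{(s,t):s\ge0,\ s^{p/2}\le t\}$ has a semidefinite lift \cite[Lectures 3 and 4]{BTN}. For $p=\infty$, we replace the constraints involving $t$ by $\sum_{l\in J_j}Y_{ll}\le1$. In both cases the total size is $O_p(\sqrt n+k)$, and $k\le1+2nD^{-1/\gamma}$.
\end{proof}

The linear lower bound is not special to power functions. Let $\mathcal S$ be the space of step functions on $[0,1)$ with rational breakpoints. For $x\in\R^n$, let $f_x\in\mathcal S$ take the value $x_i$ on $[\frac{i-1}n,\frac in)$. A norm $N$ on $\mathcal S$ is \emph{rearrangement invariant} if $N(f)$ depends only on the distribution of $|f|$. The $L_p$, Orlicz and Lorentz norms are examples. Put $B_N^n=\{x\in\R^n:N(f_x)\le1\}$.

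\begin{theorem}\label{thm:rigid}
If a rearrangement invariant norm $N$ is not a multiple of the $L_2$ norm, then there is $c_N>0$ such that $\sxc(B_N^n)\ge\nu(B_N^n)\ge c_Nn$ for all $n$.
\end{theorem}
\begin{proof}
Suppose there is no such $c_N$. As $\nu\ge1$, we have $\nu(B_N^n)=o(n)$ along some sequence $n\to\infty$. Fix $\varepsilon>0$, and let $N_\varepsilon=\max\{N,\varepsilon\|\cdot\|_{L_2}\}$. Its unit balls $C_n=B_N^n\cap\varepsilon^{-1}\sqrt nB_2^n$ satisfy $\nu(C_n)=o(n)$ along the same sequence.

The dual norm $N_\varepsilon^*(g)=\sup\{\int fg:N_\varepsilon(f)\le1\}$ is also rearrangement invariant. Averaging $f$ over the $n$ equal subintervals produces a convex combination of rearrangements of $f$, so it does not increase $N_\varepsilon$. Hence $h_{C_n}(y)=nN_\varepsilon^*(f_y)$.

Take $g\in\mathcal S$ with $\|g\|_{L_2}=1$. Let $\mu_g$ be the law of $g$ multiplied by an independent random sign, and let $X$ have independent coordinates with law $\mu_g$. Fix $\delta>0$. With probability tending to one, each value of $|g|$ is taken by $|f_X|$ and by $|g|$ on sets whose measures agree within a factor $1+\delta$. Then each of these two functions is weakly majorized by $1+\delta$ times the other. Symmetric norms are monotone under weak majorization \cite[Chapter IV]{Bhatia}, so $N_\varepsilon^*(f_X)\to N_\varepsilon^*(g)$ in probability. By bounded convergence, $w_{\mu_g}(C_n)/n\to N_\varepsilon^*(g)$.

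If $N_\varepsilon^*$ took different values at two such functions $g$, then Theorem \ref{thm:main} would give $\liminf\nu(C_n)/n>0$. So $N_\varepsilon^*$ is a multiple of the $L_2$ norm, and therefore so is $N_\varepsilon$. Letting $\varepsilon\to0$ shows the same for $N$, a contradiction.
\end{proof}

For the barrier parameter of $B_p^n$, we can determine the dependence on both $n$ and $p$.

\begin{theorem}\label{thm:barrier}
For all $n\ge1$ and $p\in[1,\infty]$, we have $c(1+\gamma^3n)\le\nu(B_p^n)\le K(1+\gamma^3n)$.
\end{theorem}

The lower bound is \eqref{eq:cubic} with $D=1$, together with $\nu\ge1$. It removes both the symmetry assumption and the logarithmic loss from \cite[Theorem 3]{BCLL}. A matching barrier is constructed in Section \ref{sec:barrier}.

\section{Self-Concordance Preliminaries}\label{sec:prelim}
We call a $C^3$ function $\Phi$ on an open convex set \emph{self-concordant} if its Hessian is positive definite, it tends to $+\infty$ at every boundary point of its domain, and
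\[
 |\nabla^3\Phi(x)[h,h,h]|\le2\,(\nabla^2\Phi(x)[h,h])^{3/2}
\]
for all $x$ and $h$. In one variable, this inequality says that $(\Phi'')^{-1/2}$ is $1$-Lipschitz. A self-concordant function on $\inter C$ is a \emph{barrier on $C$ with parameter $\nu$} if also $\langle\nabla\Phi(x),h\rangle^2\le\nu\,\nabla^2\Phi(x)[h,h]$. We use the following results of Nesterov and Nemirovskii \cite[Chapters 2 and 5]{NN}.

\begin{enumerate}
\item[(a)] Every convex body in $\R^n$ satisfies $1\le\nu(C)\le Kn$, and Euclidean balls have $\nu=1$. If $C_1\cap C_2$ has nonempty interior, then $\nu(C_1\cap C_2)\le\nu(C_1)+\nu(C_2)$. If $A:\R^m\to\Sym^r$ is affine and $\{A\succ0\}$ is nonempty and bounded, then $-\log\det A$ is a barrier with parameter $r$.
\item[(b)] A barrier with parameter $\nu$ satisfies $\langle\nabla\Phi(x),x'-x\rangle\le\nu$ for all $x\in\inter C$ and $x'\in C$.
\item[(c)] The Legendre transform $\Phi^*(y)=\sup_x(\langle x,y\rangle-\Phi(x))$ of a self-concordant function is self-concordant, and $\nabla\Phi^*$ is the inverse map of $\nabla\Phi$. If $\Phi$ has bounded domain, then $\Phi^*$ is finite everywhere.
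\item[(d)] If $0\in\inter C$, then the polar body satisfies $\nu(C^*)\le K\nu(C)$ \cite[Theorem 2.4.4 and Proposition 5.1.4]{NN}.
\end{enumerate}

By (b) and (c), the transform $\Psi=\Phi^*$ of a barrier with parameter $\nu$ is a self-concordant function on all of $\R^n$, with
\begin{equation}\label{eq:gap}
 \nabla\Psi(y)\in C,\qquad h_C(y)-\nu\le\langle y,\nabla\Psi(y)\rangle\le h_C(y).
\end{equation}
Also by (c), the inequality defining the parameter of $\Phi$ is equivalent to $\nabla^2\Psi(y)[y,y]\le\nu$ for all $y$.

It is well known that barriers pass to projections by partial minimization \cite[Chapter 5]{NN}. Since semidefinite lifts may be unbounded, we include a proof of the version we need.

\begin{lemma}\label{lem:lift}
Let $C\subseteq\R^n$ be a convex body with $0\in\inter C$ and $\sxc(C)<\infty$. There are $r\le\sxc(C)$, an injective affine map $A:\R^m\to\Sym^r$ and a linear map $\pi$ such that $P=\{A\succ0\}$ is bounded and $\pi(P)=\inter C$. The function
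\begin{equation}\label{eq:sdp}
 \Psi(y)=\max_{z\in P}\big(\langle y,\pi z\rangle+\log\det A(z)\big)
\end{equation}
is the Legendre transform of a barrier on $C$ with parameter $r$. Moreover,
\[
 \sxc(C)\ge\nu(C),\qquad\sxc(C)\ge\sqrt n,\qquad\sxc(C^*)\le\sxc(C)+1 .
\]
\end{lemma}
The first two inequalities are invariant under translation, so they hold for every convex body.
\begin{proof}
Start from an optimal lift. Move the origin to a relative interior point of the spectrahedron lying over $0$, restrict to the span of the spectrahedron, and delete the common kernel of the matrices $A(z)$. After a congruence we have $A(0)=I$ and $\pi(\{A\succ0\})=\inter C$.

If $\{A\succ0\}$ is unbounded, there is $d\ne0$ with $A(d)-I\succeq0$, and $\pi d=0$ because $C$ is bounded. Let $W=\ker(A(d)-I)$. The quadratic form $A(z)$ is positive definite on $W$ if and only if $A(z+td)\succ0$ for some $t$. So we may restrict the forms to $W$ and pass to $\R^m/\R d$ without changing the projection. This lowers $m$, and after finitely many steps $P$ is bounded. Then $A$ is injective, so $n\le m\le r^2$.

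Let $\Phi_0=-\log\det A$, so that $\Psi=\Phi_0^*\circ\pi^\intercal$. Since $\pi^\intercal$ is injective, $\Psi$ is self-concordant, and it inherits the inequality $\nabla^2\Psi(y)[y,y]\le r$. Its Legendre transform is $x\mapsto\min\{\Phi_0(z):\pi z=x\}$, which has domain $\inter C$. By (c), this is a barrier with parameter $r$.

Finally, write $A(z)=I+\sum_iz_iA_i$. By semidefinite duality, $y\in C^*$ if and only if some $X\succeq0$ with $\tr X\le1$ satisfies $\langle A_i,X\rangle=-(\pi^\intercal y)_i$ for all $i$. This is a lift of size $r+1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Fix a barrier on $C$ with parameter $\nu$, and let $\Psi$ be its Legendre transform. Write $w_\mu=w_\mu(C)$. For $\beta>0$, let $G_\mu(\beta)=\E\Psi(\beta X)$, where $X$ has independent coordinates with law $\mu$, and let $\Gamma(\beta)=G_\mu(\beta)-G_{\mu'}(\beta)$.

We start with two relations that hold for any compactly supported $\mu$ and $\mu'$. By \eqref{eq:gap}, we have $w_\mu-\nu/\beta\le G_\mu'(\beta)\le w_\mu$. Integrating over $[\beta,2\beta]$ for both measures and subtracting gives
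\begin{equation}\label{eq:dyadic}
 \beta\,|w_\mu-w_{\mu'}|\le\nu\log2+|\Gamma(\beta)|+|\Gamma(2\beta)|.
\end{equation}
Next, for $\tau\in[0,1]$, let $Z$ have independent coordinates with law $\mu_\tau=\tau\mu+(1-\tau)\mu'$. Let $\varphi_i(t)$ be the value of $\Psi(\beta Z)$ when $Z_i$ is replaced by $t$. This is a random self-concordant function on $\R$, independent of $Z_i$, and $\varphi_i'(Z_i)=\beta\,\partial_i\Psi(\beta Z)$. Differentiating the polynomial $\tau\mapsto\E\Psi(\beta Z)$ gives
\begin{equation}\label{eq:interp}
 \Gamma(\beta)=\int_0^1\sum_{i=1}^n\E\Big[\int\varphi_i\,d(\mu-\mu')\Big]\,d\tau .
\end{equation}

From now on, $\mu$ and $\mu'$ are as in the theorem. The next lemma bounds each term in \eqref{eq:interp} using only first derivatives, which \eqref{eq:gap} controls.

\begin{lemma}\label{lem:one}
If $\varphi$ is self-concordant on $\R$ and $0<\tau\le1$, then
\[
 \int\varphi\,d(\mu-\mu')\le4L\sqrt{\frac2\tau}\,\Big(\int t\varphi'(t)\,d\mu_\tau\Big)^{1/2}\Big(\int\varphi'(t)^2\,d\mu_\tau\Big)^{1/2}.
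\]
\end{lemma}
\begin{proof}
Let $\alpha=\min_{[-L,L]}\sqrt{\varphi''}$. If $|t|\le L$ and $b=\sqrt{\varphi''(t)}$, then $1/\alpha-1/b\le2L$, so
\[
 0\le1-\frac{\alpha^2}{b^2}\le2\Big(1-\frac\alpha b\Big)\le4L\alpha .
\]
That is, $0\le\varphi''-\alpha^2\le4L\alpha\,\varphi''$ on $[-L,L]$. Let $\rho(t)=\varphi(t)-\varphi(0)-t\varphi'(0)$. Integrating twice from $0$ gives
\[
 0\le\rho(t)-\frac{\alpha^2t^2}2\le4L\alpha\,\rho(t)\qquad(|t|\le L).
\]
The measures $\mu,\mu',\mu_\tau$ all have mean $0$ and variance $1$. Hence
\[
 \int\varphi\,d(\mu-\mu')\le\int\rho\,d\mu-\frac{\alpha^2}2\le4L\alpha\int\rho\,d\mu,
 \qquad\alpha^2\le2\int\rho\,d\mu_\tau .
\]
By convexity, $\varphi(t)-\varphi(0)\le t\varphi'(t)$. Thus $\int\rho\,d\mu_\tau\le\int t\varphi'\,d\mu_\tau$. Similarly, using Cauchy--Schwarz and $\tau\mu\le\mu_\tau$,
\[
 \int\rho\,d\mu\le\int t\varphi'\,d\mu\le\tau^{-1/2}\Big(\int(\varphi')^2\,d\mu_\tau\Big)^{1/2}.\qedhere
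\]
\end{proof}

We may realize $Z$ as $X_S+X'_{S^c}$. Here $X$ and $X'$ have independent coordinates with laws $\mu$ and $\mu'$, the random set $S$ is independent of them, and a subscript sets the coordinates outside the given set to zero. Since the coordinates have mean zero, subadditivity of $h_C$ and Jensen's inequality give $\E h_C(Z)\le w_\mu+w_{\mu'}\le2w$. By \eqref{eq:gap},
\[
 \sum_i\E\,Z_i\varphi_i'(Z_i)=\E\langle\beta Z,\nabla\Psi(\beta Z)\rangle\le2\beta w,\qquad
 \sum_i\E\,\varphi_i'(Z_i)^2=\beta^2\,\E\|\nabla\Psi(\beta Z)\|_2^2\le\beta^2R^2 .
\]
Insert Lemma \ref{lem:one} into \eqref{eq:interp}, and apply Cauchy--Schwarz to the sum and the expectation. This gives
\[
 \Gamma(\beta)\le\int_0^14L\sqrt{2/\tau}\,\sqrt{2\beta w}\;\beta R\,d\tau=16LR\sqrt w\,\beta^{3/2}.
\]
Exchanging $\mu$ and $\mu'$ gives the same bound for $-\Gamma(\beta)$.

Put $\Delta=|w_\mu-w_{\mu'}|$, which we may assume is positive, and $H=62LR\sqrt w$. Since $16(1+2\sqrt2)<62$, inequality \eqref{eq:dyadic} gives $\nu\log2\ge\beta\Delta-H\beta^{3/2}$ for all $\beta>0$. Taking $\sqrt\beta=2\Delta/(3H)$, we find
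\[
 \nu\ge\frac{4\Delta^3}{27H^2\log2}\ge\frac{\Delta^3}{2\cdot10^4\,L^2R^2w}.
\]
Together with Lemma \ref{lem:lift}, this proves the theorem. \qed

\section{Exponents Close to Two}
\subsection{Proof of Theorem \ref{thm:near}}
The function \eqref{eq:sdp} is analytic, with explicit bounds. This lets us repeat the previous argument with measures that share many moments.

\begin{lemma}\label{lem:analytic}
Let $\Psi$ be given by \eqref{eq:sdp}, and let $\varphi(t)=\Psi(y+tv)$ with $v\neq0$. If $\varphi''(0)\le16^{-2}$, then for every $k\ge1$, the Taylor polynomial of $\varphi$ at $0$ of degree $k$ is within $2^{-k}$ of $\varphi$ on $[-1,1]$.
\end{lemma}
\begin{proof}
Let $z_0$ be the maximizer in \eqref{eq:sdp} at $y$. A congruence changes $\Psi$ by a constant, so we may assume $A(z_0)=I$. Write $A(z)=I+U$, where $U$ ranges over a subspace $V\subseteq\Sym^r$, and let $\Pi$ be the orthogonal projection onto $V$. There is $Q\in V$ with $\langle v,\pi(z-z_0)\rangle=\langle Q,U\rangle$, and optimality of $z_0$ gives $\langle y,\pi(z-z_0)\rangle=-\tr U$. So, up to an affine function of $t$,
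\[
 \varphi(t)=\max_{U\in V,\ I+U\succ0}\big(t\langle Q,U\rangle-\tr U+\log\det(I+U)\big).
\]
The maximizer $U(t)$ is the unique feasible solution of the stationarity equation
\begin{equation}\label{eq:fixed}
 U=tQ+\Pi\big(U^2(I+U)^{-1}\big).
\end{equation}
We have $\varphi'(t)-\varphi'(0)=\langle Q,U(t)\rangle$ and $U'(0)=Q$, so $\|Q\|_F=\sqrt{\varphi''(0)}\le1/16$.

Now let $t$ be complex with $|t|\le2$, and consider the ball $\|U\|_F\le1/4$ in $V\otimes\mathbb C$. The right side of \eqref{eq:fixed} maps this ball into itself, since $\frac18+\frac1{12}<\frac14$. Its Lipschitz constant there is at most $\sum_{j\ge2}j4^{1-j}=7/9$. The iterates starting at $0$ therefore converge uniformly to a fixed point that is holomorphic in $t$ and equals $U(t)$ for real $t$.

Thus $\varphi'-\varphi'(0)$ extends holomorphically to $|t|<2$, with modulus at most $1$. By Cauchy's estimate, its $j$th Taylor coefficient has modulus at most $2^{-j}$. The remainder of $\varphi$ on $[-1,1]$ is then at most $\sum_{j\ge k}2^{-j}/(j+1)\le2^{-k}$.
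\end{proof}

Measures with equal polynomial moments and different absolute moments are a standard tool in statistics; see \cite{LNS}. We need a version that tracks the dependence on $q$.

\begin{lemma}\label{lem:moments}
Let $3/2\le q<2$ and $k\ge2$. There are probability measures $\mu,\mu'$ on $[-1,1]$ with the same first $k$ moments, both giving mass at least $1/4$ to each of $\pm1$, such that $\int|t|^q\,d(\mu-\mu')\ge c\gamma/k^2$.
\end{lemma}
\begin{proof}
Let $F_k(u)=\sum_{|j|<k}(1-|j|/k)e^{iju}\ge0$ be the Fej\'er kernel. The function
\[
 F_k(2\theta)\cos4k\theta=\sum_{|j|<k}(1-|j|/k)\cos\big(2(2k+j)\theta\big)
\]
is orthogonal to all polynomials in $\sin\theta$ of degree at most $k$. In particular, $F_k(2\theta)(1\mp\cos4k\theta)$ are probability densities with respect to $d\theta/2\pi$. Let $\mu$ and $\mu'$ be the respective laws of $\sin\theta$, each averaged with the uniform measure on $\{\pm1\}$. Only the last assertion remains to be checked.

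For $m\ge1$, a classical integral \cite[3.631]{GR} and the reflection formula give
\[
 a_m:=-\frac1{2\pi}\int_0^{2\pi}|\sin\theta|^q\cos2m\theta\,d\theta
 =\frac{\mathsf\Gamma(q+1)\sin(\pi q/2)}{2^q\pi}\cdot\frac{\mathsf\Gamma(m-q/2)}{\mathsf\Gamma(m+1+q/2)},
\]
where $\mathsf\Gamma$ is Euler's function. We have $\sin(\pi q/2)\ge2-q\ge2\gamma$. For $m\ge3$, the last ratio is at least $\mathsf\Gamma(m-1)/\mathsf\Gamma(m+2)\ge m^{-3}$. Therefore
\[
 \int|t|^q\,d(\mu-\mu')=\sum_{|j|<k}(1-|j|/k)\,a_{2k+j}\ge k\cdot c\gamma(3k)^{-3}.\qedhere
\]
\end{proof}

We now prove the theorem. By polarity we may assume $p>2$. For $p\ge3$ we have $\gamma\ge1/6$, and \eqref{eq:cubic} suffices. So let $2<p<3$ and $C=n^{1/p}B_p^n$, and assume $\sxc(C)<\infty$. Take $r$ and $\Psi$ from Lemma \ref{lem:lift}, and take $\mu,\mu'$ from Lemma \ref{lem:moments}, with $k$ to be chosen. We keep the notation $\Gamma,\mu_\tau,Z,\varphi_i$ of Section \ref{sec:main}, and let $\beta\le1/7000$.

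We first claim that
\begin{equation}\label{eq:cases}
 \Big|\int\varphi_i\,d(\mu-\mu')\Big|\le2^{1-k}+8\int|\varphi_i'|\,\mathbf 1\{|\varphi_i'|\ge17^{-2}\}\,d\mu_\tau .
\end{equation}
If $\varphi_i''(0)\le16^{-2}$, this follows from Lemma \ref{lem:analytic}. Otherwise self-concordance gives $\varphi_i''\ge17^{-2}$ on $[-1,1]$. Then $M=\max_{[-1,1]}|\varphi_i'|$ is at least $17^{-2}$, and it is attained at an endpoint, which has $\mu_\tau$-mass at least $1/4$. The left side of \eqref{eq:cases} is at most $2M$, so the claim holds in this case too.

Let $x=\nabla\Psi(\beta Z)$. Since $\varphi_i'(Z_i)=\beta x_i$, the condition $|\varphi_i'(Z_i)|\ge17^{-2}$ forces $|x_i|\ge24$. So we must bound the expectation of
\[
 T=\beta\sum_i|x_i|\,\mathbf 1\{|x_i|\ge24\}.
\]
Let $\sigma=(\frac1n\sum_i|Z_i|^q)^{1/q}$, so that $h_C(Z)=n\sigma$. Suppose first that $\sigma\ge1/4$. By \eqref{eq:gap} and $\sum_i|x_i|^p\le n$,
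\[
 \frac r\beta\ge n\sigma-\langle x,Z\rangle\ge\sum_i\Big(\frac{\sigma|x_i|^p}p+\frac{\sigma|Z_i/\sigma|^q}q-x_iZ_i\Big).
\]
Every summand is nonnegative by Young's inequality. If $|x_i|\ge24$, the $i$th summand is at least $x_i^2/12-|x_i|\ge|x_i|$. Hence $T\le r$.

If instead $\sigma<1/4$, then fewer than $n/4$ coordinates of $Z$ equal $\pm1$. By Chebyshev's inequality, this has probability at most $4/n$. Since $T\le\|x\|_1\le n$ always, we conclude that $\E T\le r+4$.

Now \eqref{eq:interp} and \eqref{eq:cases} give $|\Gamma(\beta)|\le2^{1-k}n+8(r+4)$ for every $\beta\le1/7000$. Using \eqref{eq:dyadic} with $\beta=1/14000$, we obtain
\[
 |w_\mu-w_{\mu'}|\le K(r+2^{-k}n).
\]

On the other hand, $w_\mu=n\,\E S^{1/q}$, where $S=\frac1n\sum_i|X_i|^q\in[0,1]$ has mean $s_\mu=\int|t|^q\,d\mu\in[\frac12,1]$ and variance at most $1/n$. On $[0,1]$, the function $s^{1/q}$ differs from its tangent line at $s_\mu$ by $O((s-s_\mu)^2)$. So $w_\mu=ns_\mu^{1/q}+O(1)$, and likewise for $\mu'$. The derivative of $s^{1/q}$ on $[\frac12,1]$ is at least $1/2$. By Lemma \ref{lem:moments}, and since $r\ge1$,
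\[
 \frac{c\gamma n}{k^2}\le K(r+2^{-k}n).
\]
Choose $k=\lceil K_0\log(1/\gamma)\rceil$, with $K_0$ a sufficiently large absolute constant. Then $K2^{-k}\le c\gamma/(2k^2)$ for all $\gamma\le1/6$, and so $r\ge c\gamma n/(2Kk^2)$. \qed

\subsection{The Barrier Parameter of the $\ell_p$ Ball}\label{sec:barrier}
It remains to prove the upper bound in Theorem \ref{thm:barrier}. By (a) and (d), we may assume that $p=2+\eta$, where $\eta>0$ is below a small absolute constant. As in the regression algorithm of \cite{BCLL}, we make $|\xi|^p$ quadratic near the origin. The modification is only needed on an interval of length $O(\eta)$, where it has size $O(\eta^3)$.

Fix a smooth even function $\chi$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$. Define
\[
 \psi_0(u)=\chi(u)(u^2-|u|^p),\qquad\psi(\xi)=\eta^p\psi_0(\xi/\eta),\qquad g(\xi)=|\xi|^p+\psi(\xi).
\]
Let $\cD=\frac\xi p\frac d{d\xi}$. This operator commutes with dilations and fixes $|\xi|^p$.

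The function $|u|^p+\psi_0(u)$ is smooth, and it is within $O(\eta)$ of $u^2$ in $C^3[-1,1]$. So for $|\xi|\le\eta$ we have $g''=\eta^\eta(2+O(\eta))$ and $g'''=O(1)$. For $|\xi|\ge\eta$ we have $g''\ge2\eta^\eta$ and $|g'''|=\eta g''/|\xi|$. Since $\eta^\eta\ge e^{-1/e}>2/3$, it follows that on all of $\R$,
\begin{equation}\label{eq:g}
 g''\ge1,\qquad g'''=O(g''),\qquad(\cD g)''=\frac{2g''+\xi g'''}p=O(g'').
\end{equation}
Next, $\cD^j(u^2-|u|^p)=(2/p)^ju^2-|u|^p=O(\eta|u|)$ on $[-1,1]$ for $0\le j\le3$. Hence $\cD^j\psi(\xi)$ is $O(\eta^2|\xi|)$, and it vanishes for $|\xi|\ge\eta$. Using $(\cD^j\psi)'=p\,\cD^{j+1}\psi/\xi$, we get
\begin{equation}\label{eq:psi}
 \cD^j\psi=O(\eta^3)\quad(0\le j\le3),\qquad(\cD^j\psi)'=O(\eta^2)\quad(0\le j\le2).
\end{equation}

Let $m=1+K\eta^3n$, with $K\ge1$ large enough that $n\|\cD^j\psi\|_\infty\le m/4$ for $0\le j\le3$. For $x\in\inter B_p^n$, define
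\[
 \Phi(x)=\max_{\theta\in\R}\Lambda(x,\theta),\qquad\Lambda(x,\theta)=\sum_ig(e^{\theta/p}x_i)-e^\theta+m\theta .
\]
We show that a constant multiple of $\Phi$ is a barrier with parameter $O(m)$.

Write $\xi_i=e^{\theta/p}x_i$ and $s=e^\theta(1-\|x\|_p^p)$, so that $\Lambda=-s+m\theta+\sum_i\psi(\xi_i)$. Since $\psi$ is bounded, the maximum exists, and $\Phi(x)+m\log(1-\|x\|_p^p)$ is bounded. Thus $\Phi$ tends to $+\infty$ at the boundary. Differentiation in $\theta$ fixes $s$ and applies $\cD$ to $\psi$. At any critical point in $\theta$ we therefore have $|s-m|\le m/4$, and so
\begin{equation}\label{eq:theta}
 m/2\le-\Lambda_{\theta\theta}\le3m/2,\qquad|\Lambda_{\theta\theta\theta}|\le3m/2 .
\end{equation}
Every critical point is thus a nondegenerate local maximum. Hence there is exactly one, and it depends smoothly on $x$.

Fix $h\ne0$, and restrict $\Phi$ and $\Lambda$ to the line $x+th$. The maximizer has derivative $\omega=-\Lambda_{t\theta}/\Lambda_{\theta\theta}$ with respect to $t$. The chain rule gives
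\[
 \Phi'=\Lambda_t,\qquad\Phi''=\Lambda_{tt}-\omega^2\Lambda_{\theta\theta},\qquad
 \Phi'''=\Lambda_{ttt}+3\omega\Lambda_{tt\theta}+3\omega^2\Lambda_{t\theta\theta}+\omega^3\Lambda_{\theta\theta\theta}.
\]
With $v=e^{\theta/p}h$, we have $\partial_t^l\partial_\theta^j\Lambda=\sum_i(\cD^jg)^{(l)}(\xi_i)\,v_i^l$ for $l\ge1$. In particular, $\Phi''\ge\Lambda_{tt}\ge\|v\|_2^2>0$. Put $\lambda=\sqrt{\Phi''}$. By \eqref{eq:g} and \eqref{eq:theta},
\[
 \omega=O(\lambda/\sqrt m),\qquad\Lambda_{t\theta}=O(\sqrt m\,\lambda),\qquad\Lambda_{tt\theta}=O(\lambda^2),\qquad\Lambda_{ttt}=O(\lambda^3).
\]
Since $\cD^jg=|\xi|^p+\cD^j\psi$, estimate \eqref{eq:psi} shows that $\Lambda_t$ and $\Lambda_{t\theta\theta}$ both differ from $\Lambda_{t\theta}$ by
\[
 O(\eta^2\|v\|_1)=O(\eta^2\sqrt n\,\lambda)=O(\sqrt m\,\lambda).
\]
As $m\ge1$, we conclude that $\Phi'''=O(\lambda^3)$ and $\Phi'=O(\sqrt m\,\lambda)$. Multiplying $\Phi$ by a large absolute constant makes it a self-concordant barrier with parameter $O(m)=O(1+\gamma^3n)$. \qed

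\medskip
This also shows that the exponent $3$ in Theorem \ref{thm:main} is optimal for $\nu$. That theorem reads $\nu(C)\ge c(\Delta/w)^3(w/LR)^2$. With any smaller exponent on $\Delta/w$, the proof of \eqref{eq:cubic} would contradict the barrier above for $n=\lceil\gamma^{-3}\rceil$ and $\gamma\to0$.

\section{Conclusions}
Among rearrangement invariant norms, the square root complexity found by Li and Shu occurs only for the Euclidean norm. Every other such norm needs matrices of linear size. For rational $p\ne2$, linear size is also sufficient for $B_p^n$, and Theorem \ref{thm:approx} gives the saving from approximation.

Theorem \ref{thm:main} complements the bound of \cite{LS} and does not imply it. It passes through the barrier parameter, which is $1$ for the Euclidean ball. Our numerical constants have not been optimized, so the improvement for $\ell_p$ balls is an asymptotic one.

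We have not determined how the constant in $\sxc(B_p^n)=\Theta_p(n)$ depends on $p$. In particular, we do not know whether $\sxc(B_p^n)\ge cn$ holds with one constant for all $p\ne2$. Theorem \ref{thm:barrier} shows that the corresponding statement for the barrier parameter is false, so a proof would have to use further properties of semidefinite lifts, as Theorem \ref{thm:near} does.

\section{AI Disclosure}
The proofs and the text of this paper were produced by an AI system.

\end{document}
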